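\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\NN}{\operatorname{Nm}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ST}{\operatorname{ST}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\USp}{\operatorname{USp}}
\newcommand{\End}{\operatorname{End}}
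\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Tr}{\operatorname{Trace}}

\begin{document}
\title{Maximal Frobenius traces of abelian surfaces\\ below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian surface over a number field with geometric endomorphism ring $\Z$. We prove unconditionally that the Frobenius trace of $A$ lies within a bounded distance of the Weil bound for only $O(x^{5/12})$ primes of nonsquare norm up to $x$. This is smaller than the error term conjectured for the Sato--Tate law, so it cannot be read off from an effective form of that law. For geometric Picard number $2$ or $3$ we obtain the exponents $1/2$ and $3/4$ for the primes attaining the Weil--Serre bound. The proof rests on a height bound for the equations of Humbert surfaces. For comparison we show, in every dimension, that the generalized Riemann hypothesis gives the Sato--Tate asymptotic in neighborhoods of the Weil bound of measure as small as $x^{-1/2+o(1)}$.
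\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section: introduction}

Consider an abelian variety $A$ of dimension $g\geq1$ over a number field $k$. For a prime $\p$ of good reduction, write $a_\p$ for the trace of Frobenius and $\overline a_\p:=a_\p/\sqrt{\NN(\p)}\in[-2g,2g]$ for its normalization. The Sato--Tate conjecture says that the $\overline a_\p$ are equidistributed for the image $\mu$ of the Haar measure of a compact group $\ST(A)\subseteq\USp(2g)$. Under the generalized Riemann hypothesis (GRH) and the Mumford--Tate conjecture, and for connected $\ST(A)$, Bucur, Fit\'e, and Kedlaya \cite{BFK} proved this with a power saving in the error term.

One of their applications concerns the primes at which the trace is as large as it can be. The Weil--Serre bound \cite{Ser20} reads
\begin{equation}\label{equation: WS}
|a_\p|\leq g\lfloor2\sqrt{\NN(\p)}\rfloor\,.
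\end{equation}
Let $M(x)$ be the set of primes of good reduction whose norm is a nonsquare at most $x$ and for which \eqref{equation: WS} is an equality. For $B\geq1$, define $M(x,B)$ in the same way, with the equality replaced by
$$
|a_\p|\geq2g\sqrt{\NN(\p)}-B\,.
$$
Thus $M(x)\subseteq M(x,g)$. If $A$ is a Jacobian, these are the primes modulo which the curve has nearly the largest or nearly the smallest number of points allowed by the Weil bound.

Let $d$ be the dimension of $\ST(A)$. The Sato--Tate measure suggests that there are about $x^{1-d/4}/\log(x)$ such primes of norm comparable to $x$. It is pointed out in \cite[Remark 4.11]{BFK} that for $d>2$ this quantity is lost in the error term. The difficulty would persist with the best error term that one can expect, namely $O(x^{1/2+\epsilon})$, as conjectured for elliptic curves by Akiyama and Tanigawa \cite{AT99}. Our main result passes this square-root barrier for generic abelian surfaces, over any number field and with no hypothesis on $L$-functions (see Theorem \ref{theorem: defect}).

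\begin{theorem}\label{theorem: intro1}
Let $A$ be an abelian surface over a number field $k$ with $\End(A_\Qbar)=\Z$. Then
$$
\#M(x,B)=O\big(B^{5/6}x^{5/12}+B^5\big)\qquad\text{for $x\geq2$ and $1\leq B\leq\sqrt x$}\,,
$$
where the implied constant depends only on $A$ and $k$. In particular $\#M(x)=O(x^{5/12})$, and $\#M(x,B)=o(x^{1/2})$ whenever $B=o(x^{1/10})$.
\end{theorem}

The proof goes as follows. At a large prime in $M(x)$, the reduction of $A$ is isogenous to the square of an ordinary elliptic curve whose Frobenius has discriminant $O(\sqrt x)$. Its N\'eron--Severi group modulo the polarization is then a ternary lattice of determinant $O(\sqrt x)$, which contains a vector of norm $O(x^{1/6})$. Hence the reduction lies on a Humbert surface of invariant $O(x^{1/6})$. In \S\ref{section: humbert} we show that the Humbert surfaces of invariant up to $Y$ are cut out by a Siegel modular form of weight $O(Y^{5/2})$ and logarithmic height $O(Y^{5/2}\log(Y))$. In \S\ref{section: counting} we apply the product formula to the first nonzero Taylor coefficient of this form at $A$.

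Working with a Taylor coefficient allows $A$ itself to lie on Humbert surfaces. This gives a statement for surfaces with extra endomorphisms (see Corollary \ref{corollary: maximal}).

\begin{corollary}\label{corollary: intro2}
Let $A$ be an abelian surface over $k$, and let $\rho$ be the rank of $\NS(A_\Qbar)$. Then $\#M(x)$ is $O(x^{5/12})$ if $\rho=1$, is $O(x^{1/2})$ if $\rho=2$, and is $O(x^{3/4})$ if $\rho=3$.
\end{corollary}

In the remaining case $\rho=4$, the surface is geometrically isogenous to the square of an elliptic curve with complex multiplication (CM).

We also examine how close to the Weil bound one can get by assuming GRH. It turns out that GRH reaches the square-root barrier in every dimension (see Proposition \ref{proposition: GRH} and Corollary \ref{corollary: GRH}).

\begin{proposition}\label{proposition: intro3}
Let $A$ be an abelian variety over $k$, and assume GRH for the $L$-function of every irreducible character of $\ST(A)$. For all sufficiently short intervals $I=[2g-z,2g]$ and all $x\geq3$ such that $R:=\mu(I)\sqrt x/\log(x)^2\geq1$, we have
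$$
\#\{\p:\NN(\p)\leq x,\ \overline a_\p\in I\}=\mu(I)\Li(x)\big(1+O(R^{-2/(d+2)})\big)\,.
$$
If $d\geq2$, then $\#M(x)=O(\sqrt x\log(x))$.
\end{proposition}

Earlier work on $M(x)$ has dealt mostly with elliptic curves over $\Q$. In the CM case, James and Pollack \cite{JP17} proved an asymptotic formula of order $x^{3/4}/\log(x)$. Without CM, David, Gafni, Malik, Prabhu, and Turnage-Butterbaugh \cite{DGMPT20} obtained the bound $O(x^{1/2})$ under GRH, and Gafni, Thorner, and Wong \cite{GTW21} obtained $O(x\log(\log(x))^2/\log(x)^2)$ unconditionally. For a generic abelian surface, the main theorem of \cite{BFK} gives $O(x^{11/12})$ under GRH. El Kaouni \cite{ElK26} has extended that theorem to targets which vary with the prime, again under GRH and with error terms no smaller than $x^{1/2}$. One can also bound $\#M(x)$ through an effective Chebotarev theorem, either under GRH or by means of the recently announced zero-free half-planes (see \cite{Liu26}), but those error terms exceed $x^{1/2}$ as well.

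Our strategy descends from the argument of Elkies and Murty \cite{Elk91}, which bounds the number of supersingular primes of an elliptic curve by the size of the values of Hilbert class polynomials. The case $\rho=3$ of Corollary \ref{corollary: intro2}, which for $A=E^2$ gives the bound $O(x^{3/4})$ for a non-CM elliptic curve $E$, is essentially that argument. Intersections of a point with special divisors were used by Charles \cite{Cha18}, by Shankar and Tang \cite{ST20}, and by Shankar, Shankar, Tang, and Tayou \cite{SSTT22} in the opposite direction, to produce infinitely many exceptional primes. Our Proposition \ref{proposition: intersection} is close to the upper bounds in those papers, although we prove it without Arakelov theory.

These results fall well short of an unconditional effective Sato--Tate theorem. Even for $M(x)$ they are partial: the set should be finite when $d>4$, we have no unconditional lower bound without CM, and the method does not apply to generic abelian varieties of dimension $g\geq3$ (see Remark \ref{remark: limits}).

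\subsection*{Notation and terminology} In \S\ref{section: humbert} the constants implied by the $O$-notation are absolute. Elsewhere they may depend on $A$ and $k$, and on nothing else. A prime of a number field is a nonzero prime ideal of its ring of integers. For a polynomial $P$ with integer coefficients, $\|P\|$ is the sum of the absolute values of its coefficients. Heights are absolute and logarithmic, and $h_F$ is the stable Faltings height.

\section{Humbert surfaces}\label{section: humbert}

We first recall the classical facts that we need. We then bound the height of the equation of a Humbert surface and assemble the modular form used in \S\ref{section: counting}.

\subsection{Singular relations}\label{section: relations}

Let $(J,\theta)$ be a principally polarized abelian surface over an algebraically closed field. The group
$$
\Lambda(J):=\NS(J)/\Z\theta\,,\qquad\text{with the quadratic form}\quad\Delta(L):=(L\cdot\theta)^2-2(L\cdot L)\,,
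$$
is a positive definite lattice \cite{Kan94}. The polarization identifies $\NS(J)$ with the group of Rosati-symmetric endomorphisms. If such an endomorphism has characteristic polynomial $(T-s_1)^2(T-s_2)^2$, then its class has $\Delta=(s_1-s_2)^2$. For $Y\geq1$, set
$$
r(J,Y):=\#\{\lambda\in\Lambda(J):0<\Delta(\lambda)\leq Y\}\,.
$$

Let $\HH_2$ be the Siegel upper half-space, and let $J_\tau$ be the surface with period matrix $\tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{smallmatrix}\right)\in\HH_2$. For nonzero $\lambda=(a,b,c,e,f)\in\Z^5$, let $\HH_\lambda\subseteq\HH_2$ be the locus of the singular relation
$$
a\tau_1+b\tau_2+c\tau_3+e(\tau_2^2-\tau_1\tau_3)+f=0\,,\qquad\text{of invariant}\quad\Delta(\lambda):=b^2-4ac-4ef\,.
$$
The following facts go back to Humbert; see \cite[\S4]{BW03} and \cite[Chap.~IX]{vdG88}.
\begin{enumerate}[i)]
\item The lattice $\Lambda(J_\tau)$ is isometric to the lattice of singular relations satisfied by $\tau$.
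\item If $\Delta(\lambda)>0$, then $\HH_\lambda$ is a smooth connected hypersurface, and it determines $\lambda$ up to a scalar.
\item Let $D>0$ be congruent to $0$ or $1$ modulo $4$. The hypersurfaces $\HH_\lambda$ with $\lambda$ primitive and $\Delta(\lambda)=D$ form one orbit under $\Sp_4(\Z)$. Their image in the coarse moduli space $\Aa_2$ is an irreducible closed surface $H_D$.
\end{enumerate}
The letter $D$ will always denote an integer as in iii). By i), the surface $H_D$ is stable under the automorphisms of $\C$, so it is defined over $\Q$.

\subsection{Equations}\label{section: equations}

By Igusa \cite{Igu62}, the ring of modular forms of even weight for $\Sp_4(\Z)$ is a polynomial ring in four forms $X_4,X_6,X_{10},X_{12}$, indexed by their weights and defined over $\Q$. The Satake compactification of $\Aa_2$ is the corresponding weighted projective space. Hence the closure of $H_D$ is the zero locus of an absolutely irreducible weighted homogeneous polynomial
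$$
P_D\in\Z[X_4,X_6,X_{10},X_{12}]\,,
$$
which we take to have coprime coefficients. Let $w_D$ be its weight.

As a function on $\HH_2$, the form $P_D$ vanishes to order $e_D$ along each hypersurface in iii), where $e_D=2$ for $D\in\{1,4\}$ and $e_D=1$ otherwise. Van der Geer \cite[Thm.~8.1]{vdG82} proved that
$$
\sum_{f^2\mid D}w_{D/f^2}/e_{D/f^2}=-60\,H(2,D)\,,
$$
where the sum is over those $f$ with $D/f^2\equiv0,1\pmod4$. Here $H(2,D)$ is Cohen's number: if $D=D_0f^2$ with $D_0$ a fundamental discriminant or $1$, it is $L(-1,\chi_{D_0})=O(D_0^{3/2})$ times a divisor sum of size $O(f^3)$. We will only use the consequence
\begin{equation}\label{equation: weight}
w_D=O(D^{3/2})\,.
\end{equation}

For $y\in\Aa_2(\Qbar)$ with coordinates $(y_4,y_6,y_{10},y_{12})$ in a number field $K$, put
$$
h(y):=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\log\max_i|y_i|_v^{1/i}\,.
$$
This is a Weil height for the Hodge bundle. We use two results of Faltings \cite[\S\S3--4]{Fal83}. If $J$ is the surface attached to $y$, then $h(y)=O(\max\{1,h_F(J)\})$. Moreover, an isogeny of degree $n$ changes $h_F$ by at most $\frac12\log(n)$.

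\subsection{The height of a Humbert surface}\label{section: height}

We will recover $P_D$ by interpolation through points of small height. The next lemma supplies them.

\begin{lemma}\label{lemma: curves}
The surface $H_D$ contains pairwise distinct irreducible curves $C_m$, for $m\geq2$, such that the points $y\in C_m(\Qbar)$ with $h(y)=O(\log(Dm))$ are Zariski dense in $C_m$.
\end{lemma}

\begin{proof}
Write $D=4c+b$ with $b\in\{0,1\}$, and set
$$
S:=\begin{pmatrix}b+cm&-1\\-1&m\end{pmatrix},\qquad n:=\det(S)=cm^2+bm-1\,.
$$
The matrix $S$ is positive definite, and $n$ is strictly increasing in $m$. For $\xi$ in the upper half-plane, $\xi S$ satisfies the relation $\tau_1+b\tau_2-c\tau_3=0$, which is primitive of invariant $D$. The map $\xi\mapsto\xi S$ is equivariant for
$$
\Gamma_0(n)\rightarrow\Sp_4(\Z)\,,\qquad\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\mapsto\begin{pmatrix}\alpha I&\beta S\\ \gamma S^{-1}&\delta I\end{pmatrix}.
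$$
It therefore induces a morphism $Y_0(n)\rightarrow H_D$. Let $C_m$ be the closure of its image.

The entries of $S$ are coprime, so its elementary divisors are $1$ and $n$. Consequently, if $E_\xi:=\C/(\Z+\Z\xi)$, then as unpolarized abelian varieties
$$
J_{\xi S}=\C^2/(\Z^2+\xi S\Z^2)\simeq E_\xi\times E_{n\xi}\,.
$$
In particular the morphism is not constant. If $E_\xi$ has no CM, then $\NS(J_{\xi S})$ has determinant $\pm2n$. This holds at all but countably many points of $C_m$, so the curves $C_m$ are pairwise distinct.

Finally, consider the infinitely many points of $C_m$ for which $j(E_\xi)$ is a root of unity. For these $h_F(E_\xi)=O(1)$, and $J_{\xi S}$ has an isogeny of degree $n$ to $E_\xi^2$. They are therefore algebraic, and their heights are $O(\log(2n))$ by \S\ref{section: equations}.
\end{proof}

\begin{proposition}\label{proposition: height}
We have $\log\|P_D\|=O(D^{3/2}\log(2D))$.
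\end{proposition}

\begin{proof}
For even $w$, let $V_w$ be the $\Q$-vector space of polynomials of weight $w$, with its basis of monomials. Its dimension is asymptotic to a constant times $w^3$. So we may fix an absolute integer $C\geq2$ such that, for $w:=Cw_D$, the subspace
$$
U:=P_D\cdot V_{w-w_D}\subseteq V_w
$$
has dimension $n'\geq n/2$, where $n:=\dim V_w$.

Let $\Sigma$ be the union of the sets of points given by Lemma \ref{lemma: curves} for $2\leq m\leq ww_D+2$. By \eqref{equation: weight}, these points have height $O(\log(2D))$. We claim that $U\otimes\Qbar$ consists of exactly those $F\in V_w\otimes\Qbar$ which vanish on $\Sigma$. One inclusion is clear. If $F$ vanishes on $\Sigma$, then it vanishes on $ww_D+1$ distinct curves of $H_D$. If $P_D$ did not divide $F$, the cones over these curves would be distinct irreducible components of $\{F=P_D=0\}\subseteq\mathbb A^4$. By B\'ezout's theorem that set has at most $\deg(F)\deg(P_D)\leq ww_D$ components. This proves the claim.

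The annihilator of $U\otimes\Qbar$ thus has a basis made of $n-n'$ evaluation functionals at points $y\in\Sigma$. Each has height at most $wh(y)+\frac12\log(n)$, if we use Euclidean norms at the archimedean places. A subspace and its annihilator have the same height, and this height is at most the sum of the heights of the vectors in a basis \cite[\S2.8]{BG06}. The height of $U$ is the logarithm of the covolume of the lattice $U\cap\Z^n$. So this logarithm is $O(nw\log(2D))$. As $n'\geq n/2$, Minkowski's theorem gives a nonzero $F\in U\cap\Z^n$ with
$$
\log\|F\|=O(w\log(2D))\,.
$$
By Gauss's lemma, $P_D$ divides $F$ over $\Z$. Gelfond's inequality \cite[Lemma 1.6.11]{BG06} then yields $\log\|P_D\|\leq\log\|F\|+O(w)$, and we conclude by \eqref{equation: weight}.
\end{proof}

\begin{corollary}\label{corollary: form}
For every $Y\geq2$ there is a weighted homogeneous $\Psi_Y\in\Z[X_4,X_6,X_{10},X_{12}]$ with the following properties.
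\begin{enumerate}[i)]
\item Its weight is $O(Y^{5/2})$, and $\log\|\Psi_Y\|=O(Y^{5/2}\log(Y))$.
\item Its order of vanishing at every $\tau\in\HH_2$ is exactly $r(J_\tau,Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take
$$
\Psi_Y:=\prod_{D\leq Y}P_D^{\,(2/e_D)\lfloor\sqrt{Y/D}\rfloor}\,.
$$
Since $\sum_{D\leq Y}D^{3/2}\sqrt{Y/D}=O(Y^{5/2})$, part i) follows from \eqref{equation: weight} and Proposition \ref{proposition: height}. The form $P_D^{2/e_D}$ vanishes doubly along one smooth hypersurface for each pair $\pm\lambda$ of primitive relations of invariant $D$, and nowhere else. Its order at $\tau$ is therefore the number of primitive $\lambda\in\Lambda(J_\tau)$ with $\Delta(\lambda)=D$. Each of these has $\lfloor\sqrt{Y/D}\rfloor$ positive multiples with $\Delta\leq Y$, which gives ii).
\end{proof}

\section{Reductions with small discriminant}\label{section: counting}

In this section $A$ is an abelian surface over $k$, and $\rho$ is the rank of $\NS(A_\Qbar)$. We bound the number of primes at which the Frobenius polynomial of $A$ is the square of a quadratic polynomial of small discriminant (see Theorem \ref{theorem: main}).

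Fix a polarization of $A$ defined over $k$. Over some finite extension $K/k$, it is the pullback of a principal polarization $\theta$ under an isogeny $\phi\colon A_K\rightarrow J$ \cite[\S23]{Mum70}. Let $\nu$ be the degree of $\phi$, and let $\psi\colon J\rightarrow A_K$ satisfy $\psi\phi=\nu$ and $\phi\psi=\nu$. Enlarging $K$, we give $J$ a symplectic level $3$ structure. Since $\Lambda(J_\Qbar)$ has rank $\rho-1$, we have
\begin{equation}\label{equation: r0}
r_0(Y):=r(J_\Qbar,Y)=O(Y^{(\rho-1)/2})\,,\qquad\text{and $r_0(Y)=0$ if $\rho=1$.}
\end{equation}

\subsection{An intersection bound}\label{section: intersection}

Let $\Mm$ be the moduli scheme of principally polarized abelian surfaces with symplectic level $3$ structure. It is smooth of relative dimension $3$ over $\Z[\zeta_3,1/3]$, and $\HH_2\rightarrow\Mm(\C)$ is a local isomorphism. The forms $X_i$ are sections of powers of the Hodge bundle $\omega$ on its generic fiber.

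Choose a finite set $S$ of places of $K$ that contains the archimedean places, those ramified over $\Q$, those dividing $6\nu$, and those above a prime of bad reduction of $A$. Let $\Oo$ be the ring of $S$-integers. After enlarging $S$, we may assume that $J$ defines a section of $\Mm_\Oo$ having an open neighborhood on which $\omega$ is trivial, the $X_i$ are regular, and there are \'etale coordinates $u=(u_1,u_2,u_3)$ vanishing along the section. The forms $X_i$ then have Taylor expansions
$$
x_i(u)\in\Oo[[u_1,u_2,u_3]]\,.
$$
By the implicit function theorem, these series have a positive radius of convergence at every place of $K$. All of these choices are now fixed.

For $\PP\notin S$, let $J_\PP$ be the reduction of $J$ over an algebraic closure $\overline\F_p$ of the residue field, and put $r_\PP(Y):=r(J_\PP,Y)$. Specialization embeds $\Lambda(J_\Qbar)$ isometrically in $\Lambda(J_\PP)$, so $r_\PP(Y)\geq r_0(Y)$.

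Suppose that $J_\PP$ is ordinary. It then has a Serre--Tate canonical lift $\widetilde J_\PP$ over the ring $W$ of Witt vectors of $\overline\F_p$, to which the polarization, the level structure, and all endomorphisms lift \cite[Appendix]{Mes72}. Regarding $\widetilde J_\PP$ as a complex surface through an embedding $W\hookrightarrow\C$, we obtain an isometry
\begin{equation}\label{equation: lift}
\Lambda(\widetilde J_\PP)\simeq\Lambda(J_\PP)\,.
\end{equation}

\begin{proposition}\label{proposition: intersection}
For $Y\geq2$ we have
$$
\sum_\PP\big(r_\PP(Y)-r_0(Y)\big)\log(\NN(\PP))=O\big(Y^{5/2}\log(Y)\big)\,,
$$
where the sum runs over all primes $\PP\notin S$ of ordinary reduction.
\end{proposition}

\begin{proof}
Write $r_0$ and $r_\PP$ for $r_0(Y)$ and $r_\PP(Y)$, let $w$ be the weight of $\Psi_Y$, and set
$$
f(u):=\Psi_Y\big(x_4(u),x_6(u),x_{10}(u),x_{12}(u)\big)\in\Oo[[u]]\,.
$$
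By part ii) of Corollary \ref{corollary: form}, this series has order exactly $r_0$. Let $c\in\Oo$ be a nonzero coefficient of a monomial of degree $r_0$.

For $v\in S$, the series $x_i(u)$ are bounded on a fixed $v$-adic polydisc. Cauchy's inequalities, part i) of Corollary \ref{corollary: form}, and \eqref{equation: r0} give
\begin{equation}\label{equation: upper}
\log|c|_v\leq\log\|\Psi_Y\|+O(w+r_0)=O\big(Y^{5/2}\log(Y)\big)\,.
\end{equation}

Now let $\PP\notin S$ be ordinary. As $\PP$ is unramified, we may view $\Oo$ as a subring of $W$, with $\PP W=pW$. The $W$-points of $\Mm$ given by $J$ and $\widetilde J_\PP$ have the same reduction. So the second one has coordinates $\widetilde u\in(pW)^3$, and the Taylor expansion of $\Psi_Y$ there is $f(\widetilde u+u)\in W[[u]]$. By \eqref{equation: lift} and part ii) of Corollary \ref{corollary: form}, this expansion has order $r_\PP$. It follows that
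$$
f(u)\in(u_1-\widetilde u_1,u_2-\widetilde u_2,u_3-\widetilde u_3)^{r_\PP}\subseteq(p,u_1,u_2,u_3)^{r_\PP}\qquad\text{in }W[[u]]\,.
$$
Hence $\PP^{r_\PP-r_0}$ divides $c$. Since $c$ is a nonzero $S$-integer, the proposition follows from \eqref{equation: upper} and the product formula.
\end{proof}

\subsection{The lattice of a CM square}\label{section: lattice}

To apply Proposition \ref{proposition: intersection} we need a lower bound on $r_\PP(Y)$. The determinant estimate below can also be read off from the description of abelian surfaces of Picard number $4$ by Shioda and Mitani \cite{SM74}. We give a direct proof.

\begin{lemma}\label{lemma: lattice}
Let $(J',\theta)$ be a complex principally polarized abelian surface. Suppose that an endomorphism $\alpha$ acts on its tangent space as a scalar $\sqrt{-e}$, where $e$ is a positive integer. Then $\Lambda(J')$ has rank $3$ and covolume at most $4\sqrt e$. In particular
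$$
r(J',Y)\geq\frac{Y^{3/2}}{8\sqrt e}-1\qquad\text{for every }Y\geq1\,.
$$
\end{lemma}

\begin{proof}
On $H^2:=H^2(J',\Z)=\bigwedge^2H^1(J',\Z)$, consider the operator
$$
\partial(a\wedge b):=\alpha^*a\wedge b+a\wedge\alpha^*b\,.
$$
It acts as $2\sqrt{-e}$ on $H^{2,0}$, as $0$ on $H^{1,1}$, and as $-2\sqrt{-e}$ on $H^{0,2}$. Its kernel is therefore $\NS(J')$, which has rank $4$. Let $T$ be the orthogonal complement of $\NS(J')$ in $H^2$. Then $T\otimes\C=H^{2,0}\oplus H^{0,2}$, and $\partial$ has determinant $4e$ on $T\otimes\Q$.

The lattice $H^2$ is unimodular. So its orthogonal projection to $T\otimes\Q$ is the dual lattice $T^\vee$, and $|\det\NS(J')|=[T^\vee:T]$. Since $\partial(T^\vee)=\partial(H^2)\subseteq T$, we find
$$
|\det\NS(J')|\leq[T^\vee:\partial(T^\vee)]=4e\,.
$$

We have $\theta\cdot\theta=2$, and $\Delta(L)$ is $-2$ times the self-intersection of the projection of $L$ orthogonal to $\theta$. The Gram determinant of $\Lambda(J')$ is thus $2^3\cdot|\det\NS(J')|/2\leq16e$, which proves the first assertion. By Blichfeldt's principle, a centered ball of radius $\sqrt Y$ contains at least $\frac{4\pi}3Y^{3/2}/(2^3\cdot4\sqrt e)$ lattice points, the origin included. This gives the second assertion.
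\end{proof}

\subsection{Main estimate}\label{section: main}

For a prime $\p$ of good reduction with norm $q$, the Frobenius endomorphism $\pi_\p$ of the reduction of $A$ has characteristic polynomial
\begin{equation}\label{equation: charpoly}
(T^2-t_1T+q)(T^2-t_2T+q)\,,\qquad t_1,t_2\in[-2\sqrt q,2\sqrt q]\,.
\end{equation}
Here $a_\p=t_1+t_2$ and $t_1t_2$ are integers, and $\p$ is ordinary if and only if $t_1t_2$ is prime to $q$. If $t_1=t_2$, then their common value is an integer. Let $\Pi(X)$ be the set of ordinary primes, of any norm, such that
$$
t_1=t_2\qquad\text{and}\qquad4q-t_1^2\leq X\,.
$$

\begin{theorem}\label{theorem: main}
Let $A$ be an abelian surface over $k$ with $\rho\leq3$, and set $\kappa:=(6-\rho)/(8-2\rho)$. Then
$$
\sum_{\p\in\Pi(X)}\log(\NN(\p))=O\big(X^\kappa\log(X)\big)\qquad\text{for }X\geq2\,.
$$
\end{theorem}

Thus $\kappa$ equals $5/6$, $1$, or $3/2$ according as $\rho$ equals $1$, $2$, or $3$.

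\begin{proof}
We may discard the finitely many primes that lie below a place in $S$. Let $\p\in\Pi(X)$ be any other prime, let $p$ be its residue characteristic, write $t:=t_1=t_2$, and choose a prime $\PP$ of $K$ above $\p$. Since $\pi_\p$ is semisimple, we have $\pi_\p^2-t\pi_\p+q=0$. So the endomorphism $\alpha:=\phi\,(2\pi_\p-t)\,\psi$ of $J_\PP$ satisfies
$$
\alpha^2=-e\,,\qquad e:=\nu^2(4q-t^2)\leq\nu^2X\,.
$$
As $p\nmid t$, we have $e>0$.

Lift $\alpha$ to $\widetilde J_\PP$. In characteristic zero it acts semisimply on the tangent space, with eigenvalues among $\pm\sqrt{-e}$. Frobenius has zero differential, so modulo $p$ the action is the scalar $-\nu t$. Both eigenvalues therefore reduce to $-\nu t$. Since $p\nmid2\nu t$, they cannot be opposite, and so they are equal. By Lemma \ref{lemma: lattice} and \eqref{equation: lift},
\begin{equation}\label{equation: lower}
r_\PP(Y)\geq\frac{Y^{3/2}}{8\nu\sqrt X}-1\,.
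\end{equation}

Take $Y:=CX^{1/(4-\rho)}$ for a constant $C\geq2$. Then $Y^{3/2}/\sqrt X=C^{(4-\rho)/2}\,Y^{(\rho-1)/2}$. If $C$ is large enough in terms of $A$, then \eqref{equation: r0} and \eqref{equation: lower} give
$$
r_\PP(Y)-r_0(Y)\geq Y^{(\rho-1)/2}\,.
$$
We have $\NN(\p)\leq\NN(\PP)$, so by Proposition \ref{proposition: intersection} the sum in the statement is $O(Y^{(6-\rho)/2}\log(Y))$. This is $O(X^\kappa\log(X))$.
\end{proof}

\section{Applications}\label{section: applications}

In \S\ref{section: maximal} and \S\ref{section: defect} we keep the notation of \S\ref{section: counting} and deduce the unconditional results of the introduction. In \S\ref{section: GRH}, which is independent of the rest, we treat abelian varieties of any dimension under GRH.

\subsection{Primes attaining the Weil--Serre bound}\label{section: maximal}

\begin{corollary}\label{corollary: maximal}
Let $A$ be an abelian surface over $k$ with $\rho\leq3$. Then $\#M(x)=O(x^{\kappa/2})$ for $x\geq2$.
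\end{corollary}

\begin{proof}
A prime of nonsquare norm has degree $1$ or degree at least $3$. Up to norm $x$, there are $O(x^{1/3})$ primes that have degree at least $3$ or norm at most $\max\{4,x^{1/3}\}$. Since $\kappa/2>1/3$, we may ignore them.

Let $\p\in M(x)$ be one of the remaining primes, of prime norm $p$. Put $m:=\lfloor2\sqrt p\rfloor$ and let $\epsilon$ be the sign of $a_\p$. Following Serre, we note that $m+1-\epsilon t_1$ and $m+1-\epsilon t_2$ are positive, have sum $2$, and have an integer as their product. By the inequality of arithmetic and geometric means, both equal $1$. Thus $t_1=t_2=\epsilon m$. As $0<m<p$, the prime is ordinary, and $4p-m^2<4\sqrt p$. Hence $\p\in\Pi(4\sqrt x)$. Since $\log(p)\geq\frac13\log(x)$, the corollary follows from Theorem \ref{theorem: main}.
\end{proof}

\subsection{Primes close to the Weil bound}\label{section: defect}

When $\rho=1$ we can also handle the primes with $t_1\neq t_2$.

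\begin{theorem}\label{theorem: defect}
Let $A$ be an abelian surface over $k$ with $\End(A_\Qbar)=\Z$. For $x\geq2$ and $1\leq B\leq\sqrt x$, we have
$$
\#M(x,B)=O\big(B^{5/6}x^{5/12}+B^5\big)\,.
$$
\end{theorem}

\begin{proof}
At a cost of $O(x^{1/3}+B^2)$ primes, we may restrict to those $\p\in M(x,B)$ which lie below no place in $S$ and have prime norm $p>\max\{x^{1/3},4B^2\}$. Let $\epsilon$ be the sign of $a_\p$, and write $\epsilon t_i=2\sqrt p-b_i$. Then $b_1,b_2\geq0$ and $b_1+b_2\leq B$. Moreover $b_1+b_2>0$, because $4\sqrt p$ is irrational. Therefore
$$
3p<4p-2B\sqrt p\leq t_1t_2<4p\,,
$$
which shows that $\p$ is ordinary.

Suppose first that $t_1=t_2$. Then $4p-t_1^2\leq4b_1\sqrt p\leq2B\sqrt x$, so that $\p\in\Pi(2B\sqrt x)$. As $\log(2B\sqrt x)=O(\log(p))$, Theorem \ref{theorem: main} shows that there are $O(B^{5/6}x^{5/12})$ such primes.

Suppose now that $t_1\neq t_2$, and choose $\PP$ above $\p$. The Rosati involution of our polarization of $A$, which is defined over $k$, sends $\pi_\p$ to the Verschiebung $p/\pi_\p$. This polarization is $\phi^*\theta$, so
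$$
\beta:=\phi\,(\pi_\p+p/\pi_\p)\,\psi
$$
is a symmetric endomorphism of $J_\PP$. Its characteristic polynomial is $(T-\nu t_1)^2(T-\nu t_2)^2$, whence
$$
0<\Delta(\beta)=\nu^2(t_1-t_2)^2\leq\nu^2B^2\,.
$$
For $Y:=2\nu^2B^2$ we thus have $r_\PP(Y)\geq1$, whereas $r_0(Y)=0$. By Proposition \ref{proposition: intersection}, the number of such primes is $O(B^5\log(2B)/\log(x))=O(B^5)$.
\end{proof}

\begin{remark}\label{remark: limits}
The bound of Theorem \ref{theorem: defect} also holds for an abelian variety of any dimension that has such a surface as an isogeny factor over $k$, since its set $M(x,B)$ is contained in that of the factor. It does not extend to generic abelian varieties of dimension $g\geq3$ by our method. There the loci on which the Picard number jumps have codimension at least $2$, and we know of no substitute for $\Psi_Y$ of small enough weight which is nonzero at a prescribed point. The restriction to nonsquare norms is also needed in our proof: a prime of norm $p^2$ that attains the Weil bound is supersingular.
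\end{remark}

\subsection{Shrinking intervals under GRH}\label{section: GRH}

Let $A$ now have any dimension $g\geq1$. Write $G:=\ST(A)$, which need not be connected, and let $d\geq1$ be its dimension, $\mu_G$ its Haar probability measure, and $V$ its standard representation. Let $y_\p$ be the normalized Frobenius class at a prime $\p$ of good reduction, so that $\Tr(y_\p)=\overline a_\p$.

By GRH we mean \cite[Conjecture 2.4]{BFK}: the $L$-function of each irreducible character $\chi$ of $G$ has the expected continuation and functional equation, and its nontrivial zeros lie on the critical line. We use it only through Murty's estimate \cite[Proposition 2.5]{BFK}. If $\chi$ has degree $d_\chi$ and occurs in $V^{\otimes j}$, this states that
\begin{equation}\label{equation: Murty}
\sum_{\NN(\p)\leq x}\chi(y_\p)=\Li(x)\int_G\chi\,d\mu_G+O\big(d_\chi\sqrt x\log(x+j)\big)\qquad\text{for }x\geq2\,.
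\end{equation}
We smooth by convolution on $G$ itself, and use the standard Cauchy--Schwarz bound for the Fourier algebra norm of a convolution.

\begin{proposition}\label{proposition: GRH}
Assume GRH. There is $z_0>0$ with the following property. Let $I$ be $[2g-z,2g]$ or $[-2g,-2g+z]$, where $0<z\leq z_0$. If $x\geq3$ and $R:=\mu(I)\sqrt x/\log(x)^2\geq1$, then
$$
\#\{\p:\NN(\p)\leq x,\ \overline a_\p\in I\}=\mu(I)\Li(x)\big(1+O(R^{-2/(d+2)})\big)\,.
$$
\end{proposition}

\begin{proof}
We treat $I=[2g-z,2g]$. The other case follows on translating the functions below by the central element $-1\in G$.

For $\gamma\in G$, let $|\gamma|$ be the Hilbert--Schmidt norm of $\gamma-1$, so that $|\gamma|^2=2(2g-\Tr(\gamma))$. This is a class function with $|\gamma^{-1}|=|\gamma|$ and $|\gamma\gamma'|\leq|\gamma|+|\gamma'|$. Put $G_\delta:=\{\gamma:|\gamma|\leq\delta\}$. The preimage of $I$ in $G$ is $G_\delta$ with $\delta:=\sqrt{2z}$. The function $|\gamma|^2$ vanishes only at $1$, where it has a nondegenerate minimum. By the Morse lemma, if $z_0$ is small and $0<\eta\leq\delta/4$, then
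\begin{equation}\label{equation: volumes}
\mu_G(G_\delta)\asymp\delta^d\,,\qquad\mu_G(G_\eta)\asymp\eta^d\,,\qquad\mu_G(G_{\delta\pm2\eta})=\mu(I)\big(1+O(\eta/\delta)\big)\,.
\end{equation}
Take $\eta:=\frac14\delta R^{-2/(d+2)}$. Since $1\leq R\leq\sqrt x$, we have $\eta^{-1}=O(x)$.

Let $n:=\lceil x^3\rceil$, and let $Q(\gamma):=c_n(1-|\gamma|^2/(8g))^n\geq0$, where $c_n$ is chosen so that $Q$ has integral $1$. Then $c_n=O(n^{d/2})$, so the integral $\varepsilon$ of $Q$ outside $G_\eta$ is $O(n^{d/2}e^{-n\eta^2/(8g)})=O(1/x)$. Define
$$
F^\pm:=1_{G_{\delta\pm2\eta}}*\frac{1_{G_\eta}}{\mu_G(G_\eta)}*Q\,.
$$
By the triangle inequality, $F^--\varepsilon\leq1_{G_\delta}\leq F^++\varepsilon$.

For a class function $F$, write $\widehat F(\chi)$ for its coefficient at $\chi$. The coefficient of a convolution $F_1*F_2$ is $\widehat F_1(\chi)\widehat F_2(\chi)/d_\chi$. As $Q$ is a polynomial of degree $n$ in the trace, $F^\pm$ involves only characters that occur in $V^{\otimes j}$ for some $j\leq n$. Also $|\widehat Q(\chi)|\leq d_\chi$. By Cauchy--Schwarz, Parseval, and \eqref{equation: volumes},
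$$
\sum_\chi d_\chi|\widehat{F^\pm}(\chi)|\leq\left(\frac{\mu_G(G_{\delta\pm2\eta})}{\mu_G(G_\eta)}\right)^{1/2}=O\big((\delta/\eta)^{d/2}\big)\,.
$$
Applying \eqref{equation: Murty} to each character, we find that the count in the statement is
$$
\mu(I)\Li(x)\big(1+O(\eta/\delta)\big)+O\big((\delta/\eta)^{d/2}\sqrt x\log(x)\big)\,.
$$
Here $\sqrt x\log(x)=O(\mu(I)\Li(x)/R)$, so both relative errors are $O(R^{-2/(d+2)})$.
\end{proof}

\begin{corollary}\label{corollary: GRH}
Assume GRH, and suppose that $d\geq2$. Then $\#M(x)=O(\sqrt x\log(x))$, and there are infinitely many primes $\p$ with
$$
2g\sqrt{\NN(\p)}-a_\p=O\big(\NN(\p)^{1/2-1/d}\log(\NN(\p))^{4/d}\big)\,.
$$
\end{corollary}

\begin{proof}
Let $x$ be large and take $z:=C(\log(x)^2/\sqrt x)^{2/d}$, so that $R\asymp C^{d/2}$. If the constant $C$ is large enough, Proposition \ref{proposition: GRH} shows that each of the two intervals contains $\overline a_\p$ for $\asymp\sqrt x\log(x)$ primes of norm up to $x$. This gives the second assertion, because $\log(x)^2/\sqrt x$ is eventually decreasing. A prime in $M(x)\setminus M(x/2)$ satisfies $2g-|\overline a_\p|\leq g\sqrt{2/x}\leq z$. Summing over dyadic ranges gives the first assertion.
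\end{proof}

\end{document}
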